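\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\I}{\mathcal I}
\newcommand{\dv}{\operatorname{div}}

\title{On the sharp balance between growth and coefficients\\ for partial regularity in non-autonomous problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exact range of exponents in which the local minimizers, scalar or vector valued, of convex integrals
\[
\int_\Omega F(x,Du)\,dx,\qquad \Omega\subset\R^n,
\]
with $(p,q)$-growth are of class $C^1$ outside a closed null set. The condition is
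\[
(n-1-p)\,q\le (n-1+\alpha)\,p .
\]
Here $\alpha=0$ for general integrands. For integrands depending on $|Du|$, $\alpha$ is the H\"older exponent of the coefficients, or $1-\frac{n-1}{r}$ if these belong to $W^{1,r}$. In particular there is no restriction when $p\ge n-1$. Scalar minimizers are locally bounded in the same range. If the bound is exceeded, even by a factor of arbitrarily slow growth, there are smooth integrands with minimizers that are unbounded in every open set.
\end{abstract}

\section{Introduction}

We study local minimizers $u:\Omega\to\R^N$ of
\begin{equation}\label{functional}
\mathcal F(u)=\int_\Omega F(x,Du)\,dx,
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $n\ge2$ and $N\ge1$. The integrand is convex in the gradient variable, with growth $p$ from below and $q\ge p$ from above.

It has been known since the work of Marcellini \cite{M89,M91} that regularity depends on the distance between $p$ and $q$. When $F$ depends on $x$, the admissible distance is tied to the smoothness of the coefficients. For coefficients in $W^{1,r}$, $r>n$, Eleuteri, Marcellini and Mascolo \cite{EMM} proved Lipschitz estimates when $\frac qp<1+\frac1n-\frac1r$. For coefficients in $C^{0,\alpha}$, De Filippis and Mingione \cite{DM} reached $\frac qp<1+\frac\alpha n$. Limit cases are treated in \cite{EMMP} and in the paper of Eleuteri and Passarelli di Napoli \cite{EP}, which seeks the optimal balance between growth and coefficients and is our starting point.

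Regularity at every point fails not far beyond these bounds. If $p<n<n+\alpha<q$, the Lavrentiev phenomenon may occur and scalar minimizers may be discontinuous, even on fractal sets \cite{ELM,FMM,BDS}. For large $q/p$, minimizers of autonomous integrals may be unbounded along a line \cite{Gia,M91}. For $N>1$ there are singularities already when $p=q$ \cite{SY}. The singularities exhibited in these examples all occupy null sets. This leaves a basic question, common to equations and systems:
\begin{center}
\emph{for which exponents and coefficients is every minimizer regular outside a closed null set?}
\end{center}
Without additional structure, the known partial regularity theorems require $q/p$ to be close to $1$ (see Section~\ref{sec:comparison}). To our knowledge, no example showed that any restriction is needed. We give the exact answer.

Let $1<p\le q<\infty$ and $0<\nu\le L$. We assume that $F$, $F_\xi$ and $F_{\xi\xi}$ are continuous on $\Omega\times\R^{N\times n}$ and that
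\[
F_{\xi\xi}(x,\xi)\ \text{is positive definite at every point},\eqno{\rm(H1)}
\]
\[
\nu(1+|\xi|^p)\le F(x,\xi)\le L(1+|\xi|^q),\eqno{\rm(H2)}
\]
\[
|F_\xi(x,\xi)-F_\xi(y,\xi)|\le\omega_M(|x-y|)\qquad\text{whenever }|\xi|\le M.\eqno{\rm(H3)}
\]
In (H3), $M\ge1$ is arbitrary and $\omega_M$ is a nondecreasing function with $\int_0^1\omega_M(t)\frac{dt}t<\infty$. Conditions (H1) and (H3) impose no uniformity as $|\xi|\to\infty$. We distinguish three cases, each with its own exponent $\alpha$.
\begin{itemize}
\item[(a)] \emph{General integrands.} Nothing else is assumed, and $\alpha=0$.
\item[(b)] \emph{H\"older coefficients.} $F(x,\xi)=\tilde F(x,|\xi|)$ and, for some $\alpha\in(0,1]$,
\[
|F(x,\xi)-F(y,\xi)|\le L|x-y|^\alpha(1+|\xi|^q).
\]
\item[(c)] \emph{Sobolev coefficients.} $F(x,\xi)=\tilde F(x,|\xi|)$ is weakly differentiable in $x$, and
\[
|F_x(x,\xi)|\le h(x)(1+|\xi|^q),\qquad h\in L^r(\Omega),\quad n\le r<\infty.
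\]
In this case $\alpha=1-\frac{n-1}{r}$.
\end{itemize}
The balance between growth and coefficients is expressed by
\begin{equation}\label{gap}
(n-1-p)\,q\le(n-1+\alpha)\,p .
\end{equation}
This holds for every $q$ if $p\ge n-1$, and so always in the plane.

\begin{definition}
A map $u\in W^{1,1}_{\rm loc}(\Omega;\R^N)$ is a local minimizer of \eqref{functional} if $F(x,Du)\in L^1_{\rm loc}(\Omega)$ and
\[
\int_{\operatorname{supp}\varphi}F(x,Du)\,dx\le\int_{\operatorname{supp}\varphi}F(x,Du+D\varphi)\,dx
\]
for all $\varphi\in W^{1,1}(\Omega;\R^N)$ with compact support.
\end{definition}

For a matrix $A\in\R^{N\times n}$ we define the excess
\[
\E(x_0,R,A)=\fint_{B_R(x_0)}\min\{1,|Du-A|^2\}\,F(x,Du)\,dx .
\]

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)}, one of {\rm(a), (b), (c)}, and \eqref{gap}. Let $u$ be a local minimizer of \eqref{functional}. Then
\[
\Omega_0=\Big\{x_0\in\Omega:\ \liminf_{R\to0}\E(x_0,R,A)=0\ \text{for some }A\Big\}
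\]
is open, $|\Omega\setminus\Omega_0|=0$, and $u\in C^1(\Omega_0;\R^N)$. If $\omega_M(t)\le C_Mt^\beta$ for some $\beta\in(0,1)$ and all $M$, then $u\in C^{1,\beta}_{\rm loc}(\Omega_0;\R^N)$.
\end{theorem}

The theorem concerns the minimizers of $\mathcal F$ itself, not those of a relaxation, and it holds whether or not there is a Lavrentiev gap. The same condition governs boundedness.

\begin{theorem}\label{bounded}
Let $N=1$ and let $F$ be continuous, and convex in $\xi$. Assume {\rm(H2)}, one of {\rm(a), (b), (c)}, and \eqref{gap}. Then every local minimizer of \eqref{functional} is locally bounded.
\end{theorem}

Beyond \eqref{gap} the regular set can be empty.

\begin{theorem}\label{sharp}
Let $1<p<n-1$ and $N\ge1$. Fix one of the cases {\rm(a), (b), (c)} with its exponent $\alpha$, and put $q=p\frac{n-1+\alpha}{n-1-p}$. Let $\chi:[0,\infty)\to[1,\infty)$ be nondecreasing and unbounded.

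There is an integrand $F\in C^\infty(\R^n\times\R^{N\times n})$ that satisfies {\rm(H1)--(H3)} and the assumptions of that case on $\Omega=(0,1)^n$, with $1+|\xi|^q$ replaced by $(1+|\xi|^q)\chi(|\xi|)$, and that has a local minimizer which is essentially unbounded in every nonempty open subset of $\Omega$. In case {\rm(a)}, $F$ does not depend on $x$.
\end{theorem}

The choice $\chi(t)=(1+t)^\varepsilon$ shows that Theorems \ref{main} and \ref{bounded} fail for every pair $(p,q)$ that violates \eqref{gap}.

The proof of Theorem \ref{main} has three steps.
\begin{itemize}
\item We prove a Sobolev inequality on spheres for the integrand $F$ itself, with a superlinear right-hand side. This is the only place where \eqref{gap} is used.
\item Where the excess is small, this inequality provides a comparison map of finite energy. Convexity then gives both the Euler--Lagrange system and a Caccioppoli inequality that controls the stress $F_\xi(x,Du)$.
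\item The bound on the stress allows us to linearize, and the excess decays.
\end{itemize}
At no stage is $u$ approximated in energy by smooth maps, which is why the Lavrentiev phenomenon does not interfere.

Several tools are borrowed. Cut-off functions adapted to good spheres come from Bella and Sch\"affner \cite{BS21}. Hirsch and Sch\"affner \cite{HS} combined them with convexity to prove boundedness. The dyadic truncations in Proposition \ref{sobolev} are those of Maz'ya, and the iteration of the excess is classical \cite{Giu}. For the Euler--Lagrange system of autonomous convex integrals see \cite{CKP}. In the examples, the boundary datum is made flat where the upper phase is active, an idea that goes back to Zhikov (see \cite{ELM}).

\section{Comparison with known cases}\label{sec:comparison}

\begin{enumerate}
\item {\bf Standard growth.} If $p=q$, then \eqref{gap} always holds and we recover the classical partial regularity theorem for convex integrals, see \cite{AG,Giu}.

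\item {\bf Autonomous integrals.} In case (a), condition \eqref{gap} reads $\frac1p-\frac1q\le\frac1{n-1}$. Partial regularity was known for $2\le p\le q<\min\{p+1,\frac{np}{n-1}\}$ \cite{PS}. Under $(p,q)$-bounds on $F_{\xi\xi}$, it was known for $\frac qp<1+\frac2n$ \cite{BF01} and, if $p\ge2$, for $\frac qp<1+\frac2{n-1}$ \cite{Sch}. Wider ranges were obtained for integrands with special structure \cite{AF,DKK}. For $p\ge2$, \eqref{gap} strictly contains the ranges of \cite{PS,BF01,Sch}. For instance, if $n=3$ and $p=2$, the bound $q<4$ of \cite{Sch} disappears.

For $p$ close to $1$, bounds on $F_{\xi\xi}$ at infinity give regularity for some exponents outside \eqref{gap} \cite{BS24}. Our autonomous example satisfies such bounds only when $q\ge2$.

Case (a) of Theorem \ref{bounded} is due to Hirsch and Sch\"affner \cite{HS} when $F$ satisfies a doubling condition. The new points in that theorem are the removal of this condition and cases (b) and (c).

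\item {\bf H\"older coefficients.} Bildhauer and Fuchs \cite{BF05} proved partial regularity for Lipschitz coefficients and $\frac qp<1+\frac1n$. De Maria and Passarelli di Napoli \cite{DP} proved it for H\"older coefficients and $q<\min\{p+1,\frac{np}{n-1}\}$. Case (a) already extends both ranges. Case (b) includes the double phase integrand
\[
(1+|\xi|^2)^{p/2}+a(x)(1+|\xi|^2)^{q/2},\qquad 0\le a\in C^{0,\alpha},
\]
with no assumption on the set where $a$ vanishes.

\item {\bf Sobolev coefficients.} The integrands of \cite{EP} depend on $|\xi|$, have ellipticity ratio $g$, and satisfy
\[
|F_{\xi x}|\le h(x)(1+|\xi|^2)^{\frac{p-1}2}g\big((1+|\xi|^2)^{\frac12}\big),\qquad h^n\log^{4n}(2+h)\in L^1_{\rm loc}.
\]
This gives (H3) locally, with $\omega_M(t)=C_M\log^{-3}(2+1/t)$. Suppose that $g(t)\le Ct^{q-p}$ and that $F_{\xi\xi}$ is continuous. After normalizing $F(x,0)$, we are then in case (c).

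Let $h\in L^r$, $r>n$. The Lipschitz estimate of \cite{EMM} requires $q-p<p(\frac1n-\frac1r)$, a range that closes as $r\to n$. Partial regularity holds for all $q$ if $p\ge n-1$, and otherwise exactly for
\[
q-p\le\frac{p}{n-1-p}\Big(p+1-\frac{n-1}r\Big).
\]
\end{enumerate}

\section{Preliminary results}

We write $d=n-1$ and $S_\varrho=\partial B_\varrho$. On spheres, $\nabla$ is the tangential gradient and $|\cdot|$ is the surface measure. We set
\[
F^+(x,t)=\max_{|\xi|\le t}F(x,\xi),\qquad E(t)=(1+t^2)^{p/2}-1 .
\]
The function $E$ is convex and doubling. It is comparable to $t^2$ on $[0,1]$ and to $t^p$ on $[1,\infty)$.

Until the end of Section \ref{sec:bounded} we fix $\Omega'\Subset\Omega$ and $M\ge1$. The constants $c,C>0$ may depend on $n,N,F,\Omega'$ and $M$.

If $B_R(x_0)\subset\Omega'$ and $R\le1$, we can pass to the unit ball by considering $u(x_0+Rx)/R$ and $F(x_0+Rx,\xi)$. This preserves the constants in (H2), (a), (b) and (c). For (c), note that
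\[
\|Rh(x_0+R\,\cdot)\|_{L^r(B_1)}\le R^{1-n/r}\|h\|_{L^r(\Omega)}.
\]
The modulus in (H3) becomes $\omega_M(R\,\cdot)$.

For $|A|\le M$ put
\begin{gather*}
G(x,\zeta)=F(x,A+\zeta)-F(x,A)-F_\xi(x,A)\cdot\zeta,\qquad P(x,\zeta)=G_\zeta(x,\zeta)\cdot\zeta,\\
e(x,\zeta)=\min\{1,|\zeta|^2\}\,F(x,A+\zeta).
\end{gather*}

\begin{lemma}\label{pointwise}
Assume {\rm(H1)} and {\rm(H2)}. For $x\in\Omega'$ and all $\zeta,Y\in\R^{N\times n}$,
\begin{gather}
E(|\zeta|)+\min\{|\zeta|,|\zeta|^2\}\le Ce(x,\zeta),\qquad c\,e(x,\zeta)\le G(x,\zeta)\le P(x,\zeta),\label{p1}\\
G(x,\zeta)\le C|\zeta|^2(1+|\zeta|)^q,\qquad G(x,\zeta)\le CF^+(x,M+|\zeta|),\label{p2}\\
2G_\zeta(x,\zeta)\cdot Y\le P(x,\zeta)+G(x,2Y),\label{p3}\\
|G_\zeta(x,\zeta)|+|\zeta|\le Ct^{-1}P(x,\zeta)\qquad\text{if }|\zeta|\ge t,\ \ 0<t\le1.\label{p4}
\end{gather}
\end{lemma}

\begin{proof}
On bounded sets of $\zeta$, (H1) shows that $G$ and $e$ are comparable to $|\zeta|^2$ and that $|G_\zeta|\le C|\zeta|$. Moreover $|G-F(x,A+\zeta)|\le C(1+|\zeta|)$. By (H2) and $p>1$, $G$ is therefore comparable to $F(x,A+\zeta)$ for large $|\zeta|$. This gives \eqref{p2}, and \eqref{p1} apart from $G\le P$.

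By convexity,
\[
G(x,2Y)\ge G(x,\zeta)+G_\zeta(x,\zeta)\cdot(2Y-\zeta).
\]
Taking $Y=0$ we get $G\le P$, and using $G\ge0$ we get \eqref{p3}. For $|\zeta|\le1$, \eqref{p4} follows from $P\ge c|\zeta|^2$. For $|\zeta|\ge1$ it follows from $P\ge c|\zeta|$ and from \eqref{p3} with $|Y|=1$.
\end{proof}

We recall from \cite[Lemma 7.16]{GT} that if $D$ is a ball of radius $\rho$ in $\R^k$, $f\in W^{1,1}(D)$ and $\Sigma\subset D$ has positive measure, then
\begin{equation}\label{riesz}
\Big|f(x)-\fint_\Sigma f\Big|\le C(k)\frac{\rho^k}{|\Sigma|}\int_D\frac{|Df(y)|}{|x-y|^{k-1}}\,dy\qquad\text{for a.e. }x\in D.
\end{equation}

\begin{lemma}\label{caps}
Let $D$ be a geodesic ball of radius $\rho\le\frac14$ in $S_\varrho$, where $\frac12\le\varrho\le1$. Let $f\in W^{1,1}(D)$ be nonnegative and vanish on at least half of $D$. There is $C_1=C_1(n)$ such that, for all $t>0$,
\[
|D\cap\{f\ge t\}|\le C_1\frac\rho t\int_{D\cap\{|\nabla f|>t/(C_1\rho)\}}|\nabla f| .
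\]
\end{lemma}

\begin{proof}
Since $D$ is uniformly bi-Lipschitz equivalent to a Euclidean ball, \eqref{riesz} gives
\[
f(x)\le C\int_D|x-y|^{1-d}|\nabla f(y)|\,dy,\qquad\text{where}\quad\int_D|x-y|^{1-d}\,dy\le C\rho .
\]
If $C_1$ is large, the set $\{|\nabla f|\le t/(C_1\rho)\}$ contributes at most $t/2$ to this bound. Where $f(x)\ge t$, its complement contributes at least $t/2$. Integrate over these $x$.
\end{proof}

\subsection{A Sobolev inequality on spheres}

The three cases enter only through the following property of a sphere $S=S_\varrho$:
\begin{equation}\label{S}
F(x,\xi)\le F(y,\zeta)+\Lambda|x-y|^\alpha(1+|\xi|^q)\qquad\text{for }x,y\in S,\ \ |\xi|\le|\zeta| .
\end{equation}
Here $\Lambda\ge1$, and $|x-y|^0=1$ by convention.

\begin{proposition}\label{sobolev}
Let $F$ be convex in $\xi$ and satisfy {\rm(H2)} and \eqref{S} on $S=S_\varrho$, with $\frac12\le\varrho\le1$. Assume \eqref{gap}. There are $\varepsilon_0\in(0,1]$, $\kappa\in(0,1/d]$ and $C$, independent of $\Lambda$ and $\varrho$, with the following property.

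Let $v\in W^{1,1}(S)$ be nonnegative and let $Z:S\to\R^{N\times n}$ be measurable, with $|\nabla v|\le|Z|+M$ and
\[
\I:=\int_{\{v>1/4\}}F(x,Z)\le\varepsilon_0 .
\]
Then, for all $K\ge1$,
\begin{equation}\label{sob}
\int_{\{v>1\}}F^+(x,Kv)\le C\Lambda K^{q+1}\,\I^{1+\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
Let $s=\frac{dp}{d-p}$ if $p<d$, and $s=q+1$ otherwise. Then $W^{1,p}(S)\subset L^s(S)$, $s>p$, and by \eqref{gap}
\begin{equation}\label{sq}
s\Big(1+\frac\alpha d\Big)\ge q .
\end{equation}
For $j\ge-1$ put $t_j=2^j$ and
\[
a_j=|\{v>t_j\}|,\qquad v_j=\min\{(v-t_{j-1})_+,t_{j-1}\},\qquad \I_j=\int_{\{t_{j-1}<v\le t_j\}}F(x,Z),
\]
where $t_{-2}=\frac14$. Then $\sum_j\I_j\le\I$ and $|\{v>1/4\}|\le\I/\nu$.

For small $\varepsilon_0$ each $v_j$ vanishes on half of $S$. Also $v_j=t_{j-1}$ on $\{v>t_j\}$, and $\int_S|\nabla v_j|^p\le C\I_j$ by (H2). The Sobolev inequality gives
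\begin{equation}\label{aj}
a_j\le Ct_j^{-s}\,\I_j^{s/p}.
\end{equation}

Fix $j\ge0$ with $a_{j-1}>0$ and put $T=Kt_{j+1}$. Let $\rho=C_0a_{j-1}^{1/d}$, with $C_0(n)$ so large that geodesic balls of radius $\rho$ have measure at least $2a_{j-1}$. We have $\rho\le C\I^{1/d}\le\frac14$ if $\varepsilon_0$ is small. We claim that
\begin{equation}\label{level}
\int_{\{v>t_j\}}F^+(x,T)\le C\Lambda K^{q+1}\big(\rho\,\I_j+a_j+\rho^\alpha t_j^q\,a_j\big).
\end{equation}

If $K\rho>(8C_1M)^{-1}$, then $F^+(x,T)\le2LT^q\le C(K\rho)^\alpha K^qt_j^q$, and \eqref{level} follows.

Suppose instead that $K\rho\le(8C_1M)^{-1}$. Cover $S$ by geodesic balls $D$ of radius $\rho$ with bounded overlap. For one such ball let
\[
\mu=\Big(\sup_{x\in D}F^+(x,T)-\Lambda(2\rho)^\alpha(1+T^q)-L\Big)_+ .
\]
If $\mu>0$, then \eqref{S} and $F(y,0)\le L$ give $F(y,\zeta)-F(y,0)\ge\mu$ for $y\in D$ and $|\zeta|=T$. By convexity along rays,
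\begin{equation}\label{ray}
F(y,\zeta)\ge\frac{\mu|\zeta|}T\qquad\text{for }y\in D,\ |\zeta|\ge T .
\end{equation}
This is trivially true also if $\mu=0$.

The function $v_j$ vanishes on half of $D$, so Lemma \ref{caps} applies with $t=t_{j-1}=T/(4K)$. On the set where $|\nabla v_j|>t_{j-1}/(C_1\rho)$ we have $|\nabla v_j|>2MT$. There $|Z|\ge\frac12|\nabla v_j|\ge T$, and \eqref{ray} yields $\mu|\nabla v_j|\le2TF(y,Z)$. Hence
\[
\mu\,|D\cap\{v>t_j\}|\le8C_1K\rho\int_{D\cap\{t_{j-1}<v\le t_j\}}F(y,Z).
\]
On $D$ we have $F^+(x,T)\le\mu+L+C\Lambda\rho^\alpha T^q$. Summing over the balls gives \eqref{level}.

By \eqref{aj}, \eqref{sq}, $t_j\ge1$ and $\I\le1$,
\[
a_j\le C\I_j^{s/p},\qquad \rho^\alpha t_j^q\,a_j\le Ct_j^q\,a_{j-1}^{1+\alpha/d}\le C\I_{j-1}^{s/p}.
\]
On $\{t_j<v\le t_{j+1}\}$ we have $F^+(x,Kv)\le F^+(x,T)$. Summing \eqref{level} over $j\ge0$, we bound the left-hand side of \eqref{sob} by $C\Lambda K^{q+1}(\I^{1+1/d}+\I^{s/p})$. Take $\kappa=\min\{\frac1d,\frac sp-1\}$.
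\end{proof}

The next lemma selects the spheres. We suppose that the problem has been rescaled to $B_1$.

\begin{lemma}\label{radii}
Let $F$ be continuous, convex in $\xi$, and satisfy {\rm(H2)} and one of {\rm(a), (b), (c)}. Let $\frac12\le\varrho_1<\varrho_2\le1$ and $\delta=\varrho_2-\varrho_1$. Let $u\in W^{1,1}(B_1;\R^N)$ and $0\le f\in L^1(B_{\varrho_2})$.

There is a measurable set $I\subset(\varrho_1,\varrho_2)$ with $|I|\ge\delta/2$ such that, for every $\varrho\in I$:
\begin{itemize}
\item $u\in W^{1,1}(S_\varrho;\R^N)$, and $\nabla u$ is the tangential part of $Du$;
\item $\int_{S_\varrho}f\le\frac4\delta\int_{B_{\varrho_2}}f$;
\item \eqref{S} holds on $S_\varrho$ with $\Lambda=C/\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The first property holds for almost every radius, and the second fails on a set of measure at most $\delta/4$. In case (a), \eqref{S} follows from (H2). In cases (b) and (c), $\tilde F(x,\cdot)$ is nondecreasing by convexity, and this settles (b).

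In case (c), discard a further set of measure at most $\delta/4$ to ensure that $\int_{S_\varrho}h^r\le\frac4\delta\int_{B_1}h^r$. For almost every remaining radius and every rational $t\ge0$, we have $\tilde F(\cdot,t)\in W^{1,r}(S_\varrho)$ with gradient bounded by $h(1+t^q)$. Morrey's inequality in dimension $d<r$ gives
\[
|\tilde F(x,t)-\tilde F(y,t)|\le C\delta^{-1/r}|x-y|^{1-d/r}(1+t^q)\qquad\text{on }S_\varrho .
\]
By continuity this holds for all $t$, and \eqref{S} follows.
\end{proof}

To the set $I$ we associate the cut-off functions
\begin{equation}\label{cutoff}
\theta(x)=\frac{|I\cap(|x|,\infty)|}{|I|},\qquad \eta=\theta^m,\qquad m=q+2 .
\end{equation}
They equal $1$ in $B_{\varrho_1}$ and $0$ outside $B_{\varrho_2}$. Moreover $|D\theta|\le2/\delta$, and $D\theta=0$ at almost every $x$ with $|x|\notin I$.

\section{A Caccioppoli inequality}

In this section and the next, the assumptions of Theorem \ref{main} are in force and $u$ is a local minimizer.

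\begin{lemma}\label{cacc}
There is $\varepsilon_1>0$ with the following property. Let $B_R(x_0)\subset\Omega'$ with $R\le1$, and let $\ell$ be an affine map with gradient $A$, $|A|\le M$. Put
\[
\E=\E(x_0,R,A),\qquad \W=\fint_{B_R(x_0)}E\Big(\frac{|u-\ell|}R\Big)\,dx,\qquad\omega=\omega_M(R),
\]
and suppose that $\E+\W+\omega\le\varepsilon_1$. Then
\begin{equation}\label{caccineq}
\fint_{B_{R/2}(x_0)}P(x,Du-A)\,dx\le C\big(\W+(\E+\W)^{1+\kappa}+\omega^2\big).
\end{equation}
Moreover $F_\xi(x,Du)$ is integrable in $B_{R/2}(x_0)$, and $\dv F_\xi(x,Du)=0$ there in the sense of distributions.
\end{lemma}

\begin{proof}
Rescale to $B_1$ and put $w=u-\ell$, $\sigma=F_\xi(x,Du)$. Apply Lemma \ref{radii} with $\varrho_1=\frac12$, $\varrho_2=1$ and $f=e(x,Dw)+E(|w|)$, and let $\theta,\eta$ be as in \eqref{cutoff}. Define
\[
Y=-\frac{w\otimes D\eta}\eta\quad\text{where }\eta>0,\qquad Y=0\quad\text{elsewhere}.
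\]
Then $|Y|\le4m|w|/\theta$, and $Y=0$ a.e. outside the spheres $S_\varrho$, $\varrho\in I$.

\emph{Step 1: the cost of the cut-off.} We show that
\begin{equation}\label{cost}
\int_{B_1}\eta\,G(x,2Y)\,dx\le C\big(\W+(\E+\W)^{1+\kappa}\big).
\end{equation}
Where $|w|\le1$, the first inequality in \eqref{p2} and $m=q+2$ give $\eta G(x,2Y)\le C|w|^2\le CE(|w|)$.

Where $|w|>1$, the second inequality in \eqref{p2} gives
\[
\eta\,G(x,2Y)\le C\theta^mF^+(x,K|w|),\qquad K=\frac{M+8m}\theta .
\]
Note that $K$ is constant on each sphere. We also have $F(x,Du)\le Cf$ on $\{|w|>\frac14\}$, because $F(x,Du)=e(x,Dw)$ if $|Dw|\ge1$ and $F(x,Du)\le C$ otherwise.

So for $\varrho\in I$ we can use Proposition \ref{sobolev} with $v=|w|$, $Z=Du$ and $\I\le C(\E+\W)\le\varepsilon_0$. Since $\theta^mK^{q+1}\le C$, we obtain
\[
\int_{S_\varrho\cap\{|w|>1\}}\eta\,G(x,2Y)\le C(\E+\W)^{1+\kappa}.
\]
Integration over $I$ proves \eqref{cost}. In particular $\eta F(x,A+Y)\in L^1(B_1)$.

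\emph{Step 2: a variational inequality.} Let $\psi\in C_c^\infty(B_{1/2};\R^N)$ and $\varphi=\psi-\eta w$. Since $\eta=1$ in $B_{1/2}$, we have $D\varphi=\eta(Y+D\psi-Dw)$. By convexity the quotients
\[
Q_t=\frac{F(x,Du+tD\varphi)-F(x,Du)}t,\qquad0<t\le1,
\]
decrease to $\sigma\cdot D\varphi$ as $t\downarrow0$, and
\[
Q_t\le\eta\big(F(x,A+Y+D\psi)-F(x,Du)\big).
\]
The right-hand side is integrable, because $Y=0$ on the support of $\psi$. By minimality, $\int Q_t\ge0$. Monotone convergence shows that $\sigma\cdot D\varphi$ is integrable and that
\begin{equation}\label{varineq}
\int_{B_1}\sigma\cdot D(\psi-\eta w)\,dx\ge0 .
\end{equation}

\emph{Step 3: conclusion.} Take $\psi=0$, so that $\varphi=-\eta w$. Write
\[
\sigma-F_\xi(0,A)=G_\zeta(x,Dw)+b(x),\qquad b(x)=F_\xi(x,A)-F_\xi(0,A),
\]
where $|b|\le\omega$. By \eqref{p1}, if $\varepsilon_1$ is small then $\omega|\zeta|\le\frac18G(x,\zeta)+C\omega^2$ for all $\zeta$. Together with \eqref{p3} and $G\le P$, this gives the pointwise bound
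\[
(\sigma-F_\xi(0,A))\cdot D\varphi\le-\tfrac38\,\eta P(x,Dw)+\tfrac58\,\eta G(x,2Y)+C\omega^2 .
\]
The left-hand side has nonnegative integral, by \eqref{varineq} and $\int D\varphi=0$. Thus \eqref{cost} implies \eqref{caccineq}.

By \eqref{p4}, $\sigma\in L^1(B_{1/2})$. Finally, replace $\psi$ by $k\psi$ in \eqref{varineq} and let $k\to\pm\infty$. This gives $\int\sigma\cdot D\psi=0$.
\end{proof}

\section{The decay estimate}

\begin{proposition}\label{decay}
For every $\gamma\in(0,1)$ there are $\tau\in(0,\frac1{16})$, $\varepsilon_2>0$ and $C_*$ with the following property. Suppose that $B_R(x_0)\subset\Omega'$, $R\le1$, $|A|\le M-1$ and
\[
\lambda:=\E(x_0,R,A)^{1/2}+\omega_M(R)\le\varepsilon_2 .
\]
Then there is a matrix $A'$ such that
\[
|A'-A|\le C_*\lambda,\qquad \E(x_0,\tau R,A')^{1/2}\le\tau^\gamma\,\E(x_0,R,A)^{1/2}+C_*\omega_M(R).
\]
\end{proposition}

\begin{proof}
We may assume $\lambda>0$. Rescale to $B_1$ and write $\E$ and $\omega$ as in Lemma \ref{cacc}. Constants depend on $\tau$ only when written $C_\tau$. The symbol $o(1)$ denotes a quantity that, for fixed $\tau$, tends to zero with $\varepsilon_2$, uniformly with respect to the ball and to $A$.

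Choose the affine map $\ell$ with gradient $A$ so that $w=u-\ell$ has mean zero in $B_1$. From \eqref{riesz}, Jensen's inequality and \eqref{p1} we get
\begin{equation}\label{poinc}
\int_{B_1}\big(E(|w|)+E(|Dw|)\big)\,dx\le C\E,\qquad\int_{B_1}\big(|w|+|Dw|\big)\,dx\le C\E^{1/2}.
\end{equation}
Lemma \ref{cacc} therefore applies and gives $\int_{B_{1/2}}P(x,Dw)\,dx\le C\lambda^2$.

\emph{Step 1: linearization.} Let $\mathcal A=F_{\xi\xi}(0,A)$ and
\[
\mathcal R=F_\xi(x,Du)-F_\xi(0,A)-\mathcal ADw .
\]
By Lemma \ref{cacc}, $\dv(\mathcal ADw)=-\dv\mathcal R$ in $B_{1/2}$.

Where $|Dw|\le\lambda^{1/2}$, (H3) and the uniform continuity of $F_{\xi\xi}$ on compact sets give $|\mathcal R|\le\omega+o(1)|Dw|$. Elsewhere, \eqref{p4} gives $|\mathcal R|\le\omega+C\lambda^{-1/2}P(x,Dw)$. Hence
\begin{equation}\label{rem}
\int_{B_{1/2}}|\mathcal R|\,dx\le C\omega+o(1)\lambda .
\end{equation}

\emph{Step 2: a better affine map.} Let $z$ and $\mathcal R_\delta$ be the mollifications of $w$ and $\mathcal R$ at scale $\delta=\tau^{n+3}$. They satisfy $\dv(\mathcal ADz)=-\dv\mathcal R_\delta$ in $B_{1/4}$. The interior Schauder estimate for elliptic systems with constant coefficients reads
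\[
\Theta:=\|z\|_{C^2(B_{1/8})}\le C\|z\|_{L^1(B_{1/4})}+C\|\mathcal R_\delta\|_{C^2(B_{1/4})}.
\]
By \eqref{poinc} and \eqref{rem},
\[
\Theta\le C\E^{1/2}+C_\tau\omega+o(1)\lambda .
\]
Put $\ell'(x)=\ell(x)+z(0)+Dz(0)x$ and $A'=A+Dz(0)$. For small $\varepsilon_2$ we have $|A'-A|\le\Theta\le C_\tau\lambda\le1$. In $B_{2\tau}$ we have $|u-\ell'|\le|w-z|+C\tau^2\Theta$.

By Jensen's inequality and the convexity of $E$,
\[
\int_{B_{1/8}}E\Big(\frac{|w-z|}\tau\Big)dx\le\int_{B_1}E\Big(\frac\delta\tau|Dw|\Big)dx\le\frac\delta\tau\int_{B_1}E(|Dw|)\,dx\le C\tau^{n+2}\E .
\]
Consequently
\begin{equation}\label{Wprime}
\W':=\fint_{B_{2\tau}}E\Big(\frac{|u-\ell'|}{2\tau}\Big)dx\le C\tau^2\E+C_\tau\omega^2+o(1)\lambda^2 .
\end{equation}

\emph{Step 3: conclusion.} We have
\[
\min\{1,|Du-A'|^2\}\le2\min\{1,|Dw|^2\}+2\Theta^2,\qquad F(x,Du)\le e(x,Dw)+C .
\]
Thus $\E(0,2\tau,A')\le C_\tau\lambda^2$, and for small $\varepsilon_2$ we can apply Lemma \ref{cacc} in $B_{2\tau}$ with $\ell'$. Using \eqref{p1} and \eqref{Wprime}, we find
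\[
\E(0,\tau,A')\le C\big(\W'+(C_\tau\lambda^2)^{1+\kappa}+\omega^2\big)\le C\tau^2\E+C_\tau\omega^2+o(1)(\E+\omega^2).
\]
Choose first $\tau$ so that $C\tau^2\le\frac12\tau^{2\gamma}$, and then $\varepsilon_2$ so that $o(1)\le\frac12\tau^{2\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every common Lebesgue point $x_0$ of $Du$ and $F(\cdot,Du)$ belongs to $\Omega_0$, with $A=Du(x_0)$. Hence $|\Omega\setminus\Omega_0|=0$.

Let $x_0\in\Omega_0$, with matrix $A_0$. Take a neighbourhood $\Omega'\Subset\Omega$ of $x_0$, $M=|A_0|+2$ and $\gamma\in(0,1)$. Given $\varepsilon>0$, the Dini condition allows us to choose $R\le1$ with $B_{2R}(x_0)\subset\Omega'$ and
\[
\E(y,R,A_0)^{1/2}<\varepsilon,\qquad\sum_{j\ge0}\omega_j<\varepsilon,\qquad\text{where }\omega_j=\omega_M(\tau^jR),
\]
for $y=x_0$. By continuity the same holds for all $y$ in a ball $U\subset B_R(x_0)$ centred at $x_0$.

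Define $\phi_0=\varepsilon$ and $\phi_{j+1}=\tau^\gamma\phi_j+C_*\omega_j$. Then $\sum_j(\phi_j+\omega_j)\le C_\tau\varepsilon$. Fix $\varepsilon$ so small that this sum is at most $\min\{\varepsilon_2,1/C_*\}$. By induction, Proposition \ref{decay} provides for each $y\in U$ matrices $A_j=A_j(y)$ with
\[
\E(y,\tau^jR,A_j)^{1/2}\le\phi_j,\qquad|A_{j+1}-A_j|\le C_*(\phi_j+\omega_j),\qquad|A_j-A_0|\le1 .
\]
So $A_j(y)$ converges to a matrix $A_\infty(y)$. As in \eqref{poinc},
\[
\fint_{B_{\tau^jR}(y)}|Du-A_\infty(y)|\,dx\le C_\tau\sum_{i\ge j}(\phi_i+\omega_i).
\]
The right-hand side tends to zero and does not depend on $y$. The averages of $Du$ over $B_{\tau^jR}(y)$, which are continuous in $y$, thus converge uniformly in $U$. Therefore $u\in C^1(U;\R^N)$, and this also shows that $U\subset\Omega_0$.

If $\omega_M(t)\le C_Mt^\beta$, take $\gamma\in(\beta,1)$. The last sum is then $O(\tau^{j\beta})$, and Campanato's criterion gives $Du\in C^{0,\beta}_{\rm loc}(U)$.
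\end{proof}

\section{Local boundedness}\label{sec:bounded}

\begin{proof}[Proof of Theorem \ref{bounded}]
Rescale to $B_1$. For $k>0$ and $j\ge0$ put
\[
k_j=k+1-2^{-j},\qquad R_j=\tfrac12+2^{-j-1},\qquad J_j=\int_{B_{R_j}\cap\{u>k_j\}}F(x,Du)\,dx .
\]
Suppose that $2^{j+4}J_j\le\varepsilon_0$, and let $U=B_{R_j}\cap\{u>k_{j+1}\}$. The Sobolev inequality in $W^{1,1}(B_{R_j})$, applied to $\min\{(u-k_j)_+,2^{-j-1}\}$, gives
\[
|U|\le C(2^jJ_j)^{n/(n-1)}\le C(2^jJ_j)^{1+\kappa}.
\]

Apply Lemma \ref{radii} with $\varrho_1=R_{j+1}$, $\varrho_2=R_j$ and $f=F(x,Du)\mathbf 1_{\{u>k_j\}}$. Let $w=(u-k_{j+1})_+$ and $Y=-wD\eta/\eta$, with $\eta$ as in \eqref{cutoff}. In $U$, the gradient of $u-\eta w$ is $(1-\eta)Du+\eta Y$. Minimality and convexity give
\[
J_{j+1}\le\int_U\eta F(x,Du)\,dx\le\int_U\eta F(x,Y)\,dx .
\]

We have $|Y|\le Kw$ with $K=m2^{j+3}/\theta$. Where $w\le1$ or $|x|\notin I$, (H2) gives $\eta F(x,Y)\le C2^{jq}$. On the remaining part of $U$ we use Proposition \ref{sobolev} on each sphere $S_\varrho$, $\varrho\in I$, with $v=w$, $Z=Du$, $\Lambda=C2^j$ and $\I\le2^{j+4}J_j$. Altogether,
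\[
J_{j+1}\le Cb^jJ_j^{1+\kappa},\qquad b=2^{q+4}.
\]

Choose $k$ so large that $16J_0\le\varepsilon_0$ and $CJ_0^\kappa\le b^{-1/\kappa}$. By induction $J_j\le b^{-j/\kappa}J_0$, which also keeps $2^{j+4}J_j\le\varepsilon_0$. Since $F\ge\nu$, we conclude that $u\le k+1$ a.e. in $B_{1/2}$. The lower bound follows by considering $-u$ and $F(x,-\xi)$.
\end{proof}

\section{The counterexamples}

The boundary datum will depend only on $x'=(x_1,\dots,x_{n-1})$ and will have a dense set of thin, tall peaks. The integrand makes it too expensive for a peak to decay in the direction $x_n$, so all but finitely many of the peaks cross the whole domain.

\begin{proof}[Proof of Theorem \ref{sharp}]
We write $B'$ for balls in $\R^d$. Fix the following objects:
\begin{itemize}
\item a sequence $(y_k)_{k\ge1}$ that is dense in $(0,1)^d$;
\item $\psi\in C_c^\infty(B_2')$ with $0\le\psi\le1$ and $\psi=1$ on $B_1'$;
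\item a smooth convex function $f$ with $f=0$ on $(-\infty,1]$ and $f(t)=t-2$ for $t\ge3$.
\end{itemize}
Note that $t-2\le f(t)\le(t-1)_+$ and $0\le f'\le1$.

\emph{Step 1: the parameters.} Let $c_k=2^{k(q+1)}$. Given $T_k\ge1$, set
\[
\rho_k=(2^kT_k)^{-\frac p{d-p}},\qquad b_k(x')=4T_k\,\psi\Big(\frac{x'-y_k}{\rho_k}\Big),\qquad f_k(t)=c_kT_k^q\,f\Big(\frac t{T_k}\Big).
\]
Since $q(d-p)=p(d+\alpha)$, we have
\begin{equation}\label{param}
T_k^q\rho_k^{d+\alpha}=2^{-kq},\qquad\|b_k\|_{W^{1,p}(\R^d)}\le C2^{-k},\qquad\|Db_k\|_{L^1(\R^d)}\le C\rho_k^{d-d/p}.
\end{equation}
The last quantity tends to zero as $T_k\to\infty$. We can therefore choose the $T_k$ inductively so that $T_k\ge2T_{k-1}$, $\chi(T_k)\ge c_k$ and
\begin{equation}\label{choice}
T_k\ge\sum_{l<k}\|Db_l\|_{L^\infty},\qquad\|Db_k\|_{L^1}\sum_{l<k}c_lT_l^{q-1}\le2^{-k}.
\end{equation}
Only the indices with $T_k\le t$ contribute to $\sum_kf_k(t)$, and $f_k''$ is supported in $[T_k,3T_k]$. Hence
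\begin{equation}\label{fk}
\sum_k\big(f_k(t)+tf_k'(t)+t^2f_k''(t)\big)\le C\,t^q\chi(t)\qquad\text{for }t\ge0 .
\end{equation}

\emph{Step 2: the integrand.} In case (a), denoting by $\xi_n$ the last column of $\xi$, let
\[
F(\xi)=(1+|\xi|^2)^{p/2}+\sum_kf_k(|\xi_n|).
\]
In cases (b) and (c) let
\[
F(x,\xi)=(1+|\xi|^2)^{p/2}+\sum_ka_k(x')f_k(|\xi|),\qquad a_k(x')=2^{-k}\rho_k^\alpha\,\psi\Big(\frac{2(x'-y_k)}{\rho_k}\Big).
\]
The sums are finite on bounded sets of $\xi$, and their terms are smooth and convex in $\xi$. So $F$ is smooth and satisfies (H1) and (H3).

In case (b), $[a_k]_{C^{0,\alpha}}\le C2^{-k}$. In case (c), $\|Da_k\|_{L^r}=C2^{-k}\rho_k^{\alpha-1+d/r}=C2^{-k}$, so that $h=C\sum_k|Da_k|$ belongs to $L^r(\Omega)$. The required growth conditions now follow from \eqref{fk}.

\emph{Step 3: the minimizer.} Let $u_0(x)=\sum_kb_k(x')\,\mathbf e_1$, where $\mathbf e_1\in\R^N$ is the first coordinate vector. By \eqref{param}, $u_0\in W^{1,p}(\Omega;\R^N)$. We claim that $\mathcal F(u_0)<\infty$.

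In case (a) this is clear, because $\partial_nu_0=0$. In the other cases $Db_k=0$ on the support of $a_k$. There, the first inequality in \eqref{choice} gives $|Du_0|\le T_k+\sum_{l>k}|Db_l|$. Using $f(t)\le(t-1)_+$, $a_k\le1$ and the second inequality in \eqref{choice}, we get
\[
\sum_k\int_\Omega a_kf_k(|Du_0|)\,dx\le\sum_kc_kT_k^{q-1}\sum_{l>k}\|Db_l\|_{L^1}\le\sum_l2^{-l}.
\]
This proves the claim.

By the direct method, $\mathcal F$ has a minimizer $u$ in $u_0+W_0^{1,p}(\Omega;\R^N)$, and $\mathcal F(u)<\infty$. It is a local minimizer, since every competitor of finite energy lies in the same class.

\emph{Step 4: $u$ is nowhere bounded.} Suppose that $|u|\le\Gamma$ a.e. in $U'\times J$, where $U'\subset(0,1)^d$ is a ball and $J\subset(0,1)$ is an interval. There are infinitely many $k$ with $B'_{\rho_k}(y_k)\subset U'$ and $T_k\ge\Gamma$. Fix one of them.

For a.e. $x'\in B'_{\rho_k}(y_k)$, the map $u(x',\cdot)$ is absolutely continuous on $[0,1]$. It satisfies $|u(x',0)|=|u_0(x')|\ge4T_k$, and $|u(x',\cdot)|\le T_k$ on $J$. Thus $\int_0^1|\partial_nu|\,dx_n\ge3T_k$, and $f(t)\ge t-2$ gives
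\[
\int_0^1f_k(|\partial_nu|)\,dx_n\ge c_kT_k^q .
\]
On $B'_{\rho_k/2}(y_k)$ the coefficient of $f_k$ in $F$ is at least $2^{-k}\rho_k^\alpha$, in all three cases. As $f_k$ is nondecreasing, the $k$-th term of the sum contributes to $\mathcal F(u)$ at least
\[
c(n)\,2^{-k}c_k\,T_k^q\rho_k^{d+\alpha}=c(n)>0,
\]
by \eqref{param}. This holds for infinitely many $k$, which contradicts $\mathcal F(u)<\infty$.
\end{proof}

\begin{remark}
By \eqref{fk}, the integrands built in cases (b) and (c) also satisfy
\[
c(1+|\xi|^2)^{\frac{p-2}2}\,{\rm Id}\le F_{\xi\xi}\le C(1+|\xi|^2)^{\frac{q-2}2}\chi(|\xi|)\,{\rm Id}.
\]
The same holds in case (a) if $q\ge2$. In case (c) we have, in addition, $|F_{\xi x}|\le Ch(x)(1+|\xi|^2)^{\frac{q-1}2}\chi(|\xi|)$. So condition \eqref{gap} remains sharp under the ellipticity assumptions of \cite{EP}.
\end{remark}

\begin{remark}
The argument also applies to the integral of Giaquinta and Marcellini,
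\[
\int_\Omega\Big(\sum_{i<n}|\partial_iu|^2+|\partial_nu|^4\Big)\,dx,\qquad n\ge6 .
\]
Take $p=2$, $q=\frac{2(n-1)}{n-3}<4$ and $\chi(t)=(1+t)^{4-q}$. The datum $u_0$ of case (a) has finite energy. The minimizer $u$ with this datum has $\partial_nu\in L^4$, so $\sum_kf_k(|\partial_nu|)$ is integrable by \eqref{fk}. Step 4 then shows that $u$ is unbounded in every open subset of $(0,1)^n$.
\end{remark}

\end{document}
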